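\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\OP}{\mathbf{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\arc}{\operatorname{arc}}
\newcommand{\h}{\hbar}
\newcommand{\lh}{|\log\hbar|}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ml}{\mathcal}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}

\begin{document}

\title[Equidistribution beyond the Ehrenfest time]{Equidistribution beyond the Ehrenfest time for the perturbed Schr\"odinger equation on hyperbolic surfaces}
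\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the evolution generated by $-\h^2\Delta/2+\eps V$ on a compact hyperbolic surface. For nondegenerate $V$ and $\h^\nu\le\eps\to0$, Rivi\`ere proved that data in a spectral window of size $\h$ equidistribute at time $c|\log\eps|$ if $\nu<1/2$ and $1<c<\min\{3/2,1/(2\nu)\}$. We extend this to $\nu<1$ and $1<c<1/\nu$. For prescribed data and almost every smooth $V$, we remove the upper bound on $c$. When $\h^{1-\gamma}\le\eps\le\h^\gamma$, we reach all times up to $\exp(\lh^\theta)$, for any $\theta<1$. In the same range of $\eps$ and for almost every $V$, all solutions localized in energy are equidistributed at most times of any interval much longer than $\lh$. In particular, the perturbed operator satisfies quantum unique ergodicity.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, connected, oriented surface without boundary, of constant curvature $-1$. For a smooth real potential $v$ and $0<\h\le1$, set
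$$P_v:=-\frac{\h^2\Delta}{2}+v,\qquad U_v(t):=e^{-itP_v/\h},\qquad p_v(x,\xi):=\frac{|\xi|^2}{2}+v(x).$$
Let $G_v^t$ be the Hamiltonian flow of $p_v$, and $L$ the Liouville probability measure on $S^*M=\{p_0=1/2\}$. Given $V\in\ml C^\infty(M,\IR)$, a coupling constant $\eps=\eps_\h\to0^+$ and normalized data $\psi_\h\in L^2(M)$, we are interested in the Wigner distributions
$$\mu_\h(\tau)(a):=\la\Op(a)U_{\eps V}(\tau)\psi_\h,U_{\eps V}(\tau)\psi_\h\ra,\qquad a\in\ml C_c^\infty(T^*M),$$
where $\Op$ is a semiclassical quantization. The problem is to find the times $\tau=\tau_\h$ at which the perturbation forces $\mu_\h(\tau)$ to approach $L$.

Eswarathasan and Rivi\`ere~\cite{ER} obtained such an equidistribution for prescribed data, for most potentials in a finite-dimensional family, and on average in time. Rivi\`ere~\cite{Ri} removed both averages for data in a spectral window of size $\h$. These two works require $\eps\gg\sqrt\h$, and they stop before $\frac32|\log\eps|$ and before the Ehrenfest time $\frac12\lh$. The question of longer times is raised in~\cite[Section 2]{ER}. More recently, random potentials oscillating at a scale $\h^\beta$ were used by Ingremeau and Vogel~\cite{IV} to study evolved Lagrangian states, and by Moy~\cite{Mo} to study spectral statistics. In this article $V$ is one smooth function, independent of $\h$, and we go far beyond logarithmic times.

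Long times are related to the quantum unique ergodicity conjecture of Rudnick and Sarnak~\cite{RS}, which predicts that all eigenfunctions of $\Delta$ equidistribute. It holds for Hecke eigenfunctions~\cite{Li}. In general, the limit measures are known to have positive entropy~\cite{An,AN} and full support~\cite{DJ}; see~\cite{Ha} for a recent account. Chatterjee and Galkowski~\cite{CG} obtained quantum unique ergodicity after a small nonlocal random perturbation of a Laplacian. We obtain it after a perturbation by a small smooth potential.

\section{Statement of the main results}

We use two assumptions. The first is that of~\cite{Ri}:
\begin{equation}\label{e:narrow}
\lim_{R\to\infty}\limsup_{\h\to0}\big\|\mathbf 1_{[1-R\h,1+R\h]}(-\h^2\Delta)\psi_\h-\psi_\h\big\|=0.
\end{equation}
The second allows many more data, for instance coherent states: for some $\gamma>0$,
\begin{equation}\label{e:wide}
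\h^{1-\gamma}\le\eps_\h\le\h^\gamma\quad\text{and}\quad\big\|\mathbf 1_{[1-\h^\gamma,1+\h^\gamma]}(-\h^2\Delta)\psi_\h-\psi_\h\big\|\to0.
\end{equation}
Let $X_0$ be the geodesic vector field. Following~\cite{Ri}, we define on $S^*M$
$$f_V(x,\xi):=\la d_xV,\xi^\perp\ra,\qquad\ml C_V:=\bigcap_{j\ge0}\{X_0^jf_V=0\}.$$
The main theorem of~\cite{Ri} can be put in the following form. Assume~\eqref{e:narrow}, $\mu_\h(0)\to\mu_0$ and $\eps\ge\h^\nu$. Assume also that $c_1|\log\eps|\le\tau_\h\le c_2|\log\eps|$, where
$$\nu<1/2,\qquad1<c_1\le c_2<\min\{3/2,1/(2\nu)\}.$$
Then every accumulation point $\mu$ of $\mu_\h(\tau_\h)$ is a probability measure on $S^*M$ such that
\begin{equation}\label{e:lower}
\mu\ge(1-\mu_0(\ml C_V))L.
\end{equation}
In particular, $\mu=L$ if $\ml C_V=\emptyset$.

\subsection{Random potentials}
Let $(e_j)_{j\ge3}$ be a real orthonormal eigenbasis of $-\Delta$, ordered by increasing eigenvalue. Fix any $V_0\in\ml C^\infty(M,\IR)$. The expression \emph{almost every $V$} refers to the law of
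\begin{equation}\label{e:gauss}
V=V_0+\sum_{j\ge3}j^{-\log\log j}\,\mathsf g_je_j,
\end{equation}
where the $\mathsf g_j$ are independent standard Gaussian variables. This law has full support in $\ml C^\infty(M,\IR)$, and $\ml C_V=\emptyset$ almost surely (Appendix~\ref{a:CV}).

\subsection{Main theorems}
Our first result holds for every potential.

\begin{theo}\label{t:A}
Let $V\in\ml C^\infty(M,\IR)$. Assume~\eqref{e:narrow}, $\mu_\h(0)\to\mu_0$, $\eps_\h\to0$ and
$$\eps_\h\tau_\h\to0,\qquad\eps_\h e^{\tau_\h}\to\infty,\qquad\h e^{\tau_\h}\to0.$$
Then every accumulation point of $\mu_\h(\tau_\h)$ satisfies~\eqref{e:lower}. In particular, the theorem of~\cite{Ri} holds for all $\nu<1$ and $1<c_1\le c_2<1/\nu$.
\end{theo}

For almost every potential, equidistribution persists long after the time $\lh$.

\begin{theo}\label{t:B}
Let $\h$ run through a sequence $(\h_n)$, repetitions being allowed, with $\sum_n\h_n^N<\infty$ for some $N>0$. Fix $\eps_\h$ and $\psi_\h$ satisfying~\eqref{e:wide}. Then, for almost every $V$, every $0<\theta<1$ and every $a\in\ml C_c^\infty(T^*M)$,
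$$\sup\Big\{|\mu_\h(\tau)(a)-L(a)|:\ \lh\le\tau\le\exp(\lh^\theta)\Big\}\longrightarrow0.$$
If the data satisfy~\eqref{e:narrow}, the lower endpoint $\lh$ can be replaced by $|\log\eps_\h|+R_\h$, for any $R_\h\to\infty$.
\end{theo}

For example, the data may run through a whole eigenbasis of $\Delta$. The next result treats all data at once, including data which depend on $V$, and has no upper bound on time.

\begin{theo}\label{t:C}
Almost every $V$ has the following property. For all $\eps_\h$ and $\psi_\h$ satisfying~\eqref{e:wide}, all bounded intervals $I_\h\subset\IR$ with $|I_\h|/\lh\to\infty$, and all $a\in\ml C_c^\infty(T^*M)$,
$$\frac1{|I_\h|}\int_{I_\h}|\mu_\h(\tau)(a)-L(a)|\,d\tau\longrightarrow0.$$
\end{theo}

\subsection{Some corollaries}
In the notation of~\cite{Ri}, the constant $c_2$ becomes arbitrary.

\begin{coro}\label{c:all}
Let $(\h_n)$ be as in Theorem~\ref{t:B}. Fix data satisfying~\eqref{e:narrow}, and $\eps_\h\to0$ with $\eps_\h\ge\h^\nu$ for some $\nu<1$. For almost every $V$ and all $1<c_1\le c_2<\infty$, we have $\mu_\h(\tau_\h)\to L$ whenever $c_1|\log\eps_\h|\le\tau_\h\le c_2|\log\eps_\h|$.
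\end{coro}

\begin{proof}
It suffices to treat integer $c_2$. Apply Theorem~\ref{t:A} along the indices for which $\eps_\h\ge\h^{1/(2c_2)}$, and Theorem~\ref{t:B} along the others.
\end{proof}

\begin{coro}[Quantum unique ergodicity]\label{c:que}
Almost every $V$ has the following property. If $\h^{1-\gamma}\le\eps\le\h^\gamma$ for some $\gamma>0$, if $E_\h\to1/2$, and if
$$\|\psi_\h\|=1,\qquad\|(P_{\eps V}-E_\h)\psi_\h\|=o(\h/\lh),$$
then $\la\Op(a)\psi_\h,\psi_\h\ra\to L(a)$ for every $a\in\ml C_c^\infty(T^*M)$.
\end{coro}

\begin{proof}
Replacing $(\h,\eps)$ by $(\h/\sqrt{2E_\h},\eps/(2E_\h))$, we may assume $E_\h=1/2$. Then~\eqref{e:wide} holds with exponent $\gamma/2$. Moreover $\mu_\h(\tau)(a)=\mu_\h(0)(a)+o(1)$ on some interval $I_\h$ with $|I_\h|/\lh\to\infty$. Apply Theorem~\ref{t:C}.
\end{proof}

\begin{rema}
Let $w_\h$ be a normalized Gaussian beam along a geodesic arc, so that $\|(P_0-1/2)w_\h\|=O(\h)$. If $\eps=O(\h)$, the data $U_{\eps V}(-\tau_\h)w_\h$ satisfy~\eqref{e:narrow}, whatever $\tau_\h$ is. Hence the condition $\eps/\h\to\infty$, implicit in Theorem~\ref{t:A}, is necessary. The data $U_0(-\tau_\h)w_\h$ show that one cannot allow $c_1<1$ in Corollary~\ref{c:all}, because the perturbation has no effect at such times when $\nu<1/2$~\cite[Section 2]{ER}. Finally, solutions are almost periodic in time. So some upper bound on $\tau$ is needed in Theorem~\ref{t:B}, and some average is needed in Theorem~\ref{t:C}.
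\end{rema}

\begin{rema}
Past the time $\lh$, we do not prove equidistribution for all data and at every time simultaneously. The null set in Theorem~\ref{t:B} may depend on the data, and Theorem~\ref{t:C} discards a small proportion of times. We do not treat variable curvature, and Corollary~\ref{c:que} says nothing about $\eps=0$.
\end{rema}

\subsection{Organization of the article}
Section~\ref{s:geom} contains the dynamical and geometric lemmas. Theorem~\ref{t:A} is proved in Section~\ref{s:classical}. As in~\cite{Ri}, spectral localization is converted into horocycle invariance, but a commutator replaces structural stability. Section~\ref{s:tools} shows that states carried by thin sets equidistribute shortly before time $\lh$, and extracts a small-scale noise from $V$. In Section~\ref{s:prescribed}, a Fourier transform in the noise variables reduces any state to such thin states, which gives Theorem~\ref{t:B}. In Section~\ref{s:revivals}, the noise is used to exclude revivals, which gives Theorem~\ref{t:C}. The appendices concern the semiclassical calculus, a matrix inequality, and the set $\ml C_V$.

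\section{Properties of the geodesic and horocycle flows}\label{s:geom}

\subsection{The perturbed flow}
Let $X^u$ and $X^s$ be the unit unstable and stable vector fields on $S^*M$. We extend $X_0,X^u,X^s$, and all functions on $S^*M$, to $T^*M\setminus0$ so that they are invariant under dilations. Together with $X^r=\xi\cdot\partial_\xi$, these fields form a frame, which we declare orthonormal. In this frame, $dG_0^t=e^{tD}$ along $S^*M$, where
$$DX^u=X^u,\qquad DX^s=-X^s,\qquad DX^r=X_0,\qquad DX_0=0.$$
For $f\in\ml C^\infty(S^*M)$, let $f^u,f^s\in\ml C^\infty(S^*M)$ be the components of its Hamiltonian vector field $\{f,\cdot\}$ along $X^u$ and $X^s$. They do not depend on how $f$ is extended off $S^*M$. The generator of rotations in the fibres is a constant multiple of $X^u-X^s$. It follows that $V^u$ is a nonzero constant multiple of $f_V$.

\begin{lemm}\label{l:flow}
Let $v$ stay in a bounded subset of $\ml C^\infty(M,\IR)$, with $\|v\|_{\ml C^2}\le\delta\le1/100$. On $\Sigma=\{|p_v-1/2|\le10\delta\}$ and for $|t|\le1/\delta$,
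$$\|dG_v^t-e^{tD}\|\le C\delta|t|e^{|t|},$$
and the derivatives of order $k$ of $G_v^t$ are $O(e^{k|t|})$.
\end{lemm}

\begin{proof}
The set $\Sigma$ is invariant. On it the linearized equation is $\dot w=(D+O(\delta))w$, and $\|D\|=1$. Gronwall's lemma gives the first bound. For a smooth function $a$, let $m_k(n)=\sup_\Sigma|\nabla^k(a\circ G_v^{\pm n})|$. By the chain rule,
$$m_k(n+1)\le e^{k(1+C\delta)}m_k(n)+C_k\sum_{1\le j<k}m_j(n).$$
Induction on $k$ gives $m_k(n)=O(e^{k(1+C\delta)n})$, which proves the second bound.
\end{proof}

\subsection{Horocycle averages}
Let $H^y$ be the flow of $X^u$. We use the following quantitative form of Furstenberg's unique ergodicity theorem. It is due to Burger~\cite{Bu} for $\sigma=0$ and to Venkatesh~\cite[Lemma 3.1]{Ve} in general; see also~\cite{FFT}.

\begin{theo}\label{t:horo}
There exist $\kappa,k_0,C>0$ such that, for all smooth $a$ with $L(a)=0$, all $\rho\in S^*M$, $\sigma\in\IR$ and $Y\ge1$,
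$$\Big|\frac1Y\int_0^Ye^{-i\sigma y}a(H^y\rho)\,dy\Big|\le CY^{-\kappa}\|a\|_{\ml C^{k_0}}.$$
The same holds for the flow of $X^s$.
\end{theo}

In particular, if $L(a)=0$ and $b_Y=-\int_0^Y(1-y/Y)\,a\circ H^y\,dy$, then
\begin{equation}\label{e:cobord}
X^ub_Y\to a\quad\text{uniformly as }Y\to\infty.
\end{equation}
This gives a weighted version of the classical large deviation bound.

\begin{lemm}\label{l:LD}
Let $a$ be smooth and real with $L(a)=0$, and let $\alpha>0$. There is $c>0$ such that, for all $R>0$ and all measurable $\sigma:[0,R]\to[-1,1]$,
$$L\Big\{\frac1R\int_0^R\sigma(s)\,a\circ G_0^s\,ds>\alpha\Big\}\le e^{-cR}.$$
\end{lemm}

\begin{proof}
Choose $b$ with $|a-X^ub|\le\alpha/4$. Put $S_t=\int_0^t\sigma(s)\,a\circ G_0^s\,ds$ and $I(t)=\int e^{zS_t}dL$, with $z>0$. We have $|X^uS_t|\le Ce^t$ and $(X^ub)\circ G_0^t=e^{-t}X^u(b\circ G_0^t)$. Integrating by parts gives $|I'|\le z(\alpha/4+Cz)I$. For small $z$ we get $I(R)\le e^{z\alpha R/2}$, and Markov's inequality concludes.
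\end{proof}

\subsection{Thin sets}
Fix $0<r_0<1$ such that $100r_0$ is less than the injectivity radius. A \emph{segment} is a piece of length $2r_0$ of an orbit in $S^*M$. The \emph{bush} at $x\in M$ is $\ml B_x=\bigcup_{|s|\le r_0}G_0^s(S_x^*M)$. We call $(\Gamma',\Gamma)$ a \emph{thin pair} if both sets are segments, or if both are the same bush.

\begin{lemm}\label{l:angular}
For every thin pair there are real $f,\phi\in\ml C^\infty(S^*M)$ such that $f$ is constant on $\Gamma$ and constant on $\Gamma'$, $\phi=1$ within distance $c$ of $\Gamma'$, and $|f^u|,|f^s|\ge c$ on $\supp\phi$. The constant $c>0$ and the $\ml C^k$ norms of $f,\phi$ are uniform in the pair.
\end{lemm}

\begin{proof}
Choose $x$ with $\Gamma'\subset\ml B_x$. Let $\ml K$ be the Killing field of rotations about $x$ on $B(x,10r_0)$, and put $f_x(y,\xi)=\xi(\ml K(y))$. This function is constant along orbits and vanishes on $\ml B_x$. Its Hamiltonian field commutes with the geodesic flow, and on $S_x^*M$ it generates the rotations of the fibre. So $|f_x^u|$ and $|f_x^s|$ are bounded below near $\ml B_x$, which provides $\phi$.

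If the projection of $\Gamma$ misses $B(x,3r_0)$, define $f$ by cutting off $f_x$ between the radii $2r_0$ and $3r_0$. Otherwise this projection lies in $B(x,5r_0)$, and we cut off between $6r_0$ and $7r_0$.
\end{proof}

For $\rho\in S^*M$, let $\arc(\rho)$ be the projection to $M$ of $\{G_0^s\rho:0\le s\le r_0\}$.

\begin{lemm}\label{l:cover}
Let $n\ge1$, $0<\ell<r_0$, and let $E\subset M$ be a union of at most $n/\ell$ closed balls of radius $\ell$. Then $\{\rho:\arc(\rho)\subset E\}$ lies within distance $Cn\ell$ of a union of at most $Cn$ segments.
\end{lemm}

\begin{proof}
Attach to $\rho$ the two segments $G_0^{[-r_0,r_0]}\rho$ and $-G_0^{[0,2r_0]}\rho$, where the sign reverses covectors. Suppose two points of $\arc(\rho')$, at distance $d$ from each other, lie within $2\ell$ of $\arc(\rho)$. Then the two geodesics have the same direction up to sign and up to $O(\ell/d)$. So $\rho'$ is within $C_1\ell/d$ of a segment attached to $\rho$.

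Let $j_0=\lfloor4n/r_0\rfloor+1$. Choose successively points of our set, each at distance more than $2C_1j_0\ell/r_0$ from the segments attached to the previous ones. Suppose that $j_0$ points can be chosen. For each of their arcs, a length at least $r_0/2$ lies at distance more than $2\ell$ from all previous arcs. Covering it takes at least $r_0/(4\ell)$ balls, none of which meets a previous arc. This requires more than $n/\ell$ balls in total. Hence the process stops earlier, which proves the lemma.
\end{proof}

\section{Reduction to classical dynamics}\label{s:classical}

We write $a\in S(\lambda)$ when $|\partial^\alpha a|\le C_\alpha\lambda^{|\alpha|}$ for all $\alpha$. For $a$ on $S^*M$, $\Op(a)$ denotes the quantization of $\zeta(p_0)a$, where $\zeta\in\ml C_c^\infty((0,1),[0,1])$ is fixed and equals $1$ on $[1/4,3/4]$. For an operator $A$ we set $A_v(t)=U_v(-t)AU_v(t)$.

\subsection{Observables depending on two times}
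Fix $\chi_0\in\ml C_c^\infty((-4,4),[0,1])$ equal to $1$ on $[-3,3]$. With $v,\delta$ as in Lemma~\ref{l:flow}, put
$$\chi=\chi_0\Big(\frac{p_v-1/2}{\delta}\Big),\qquad\tilde\chi=\chi_0\Big(\frac{p_v-1/2}{2\delta}\Big).$$
Let $\lambda\ge1$ and $1\le t\le1/\delta\le e^{t/4}$. Set
$$\eta=\h e^t,\qquad\ml E=\lambda^4\eta^{1/2}+\lambda e^{-t/2}+\lambda\delta t,$$
and assume $\ml E\le1$. For a function $c(\rho,\rho')$ on $S^*M\times S^*M$, define
$$\OP(c):=U_v(-t/2)\Op(c^\sharp)U_v(t/2),\qquad c^\sharp:=\chi\cdot c\big(G_v^{-t/2},G_v^{t/2}\big).$$
The device of doubling the Ehrenfest time by working at the middle time comes from Anantharaman and Nonnenmacher~\cite{AN}.

\begin{lemm}\label{l:two}
Let $c,\phi,a\in S(\lambda)$, and let $f\in S(1)$ be real. In operator norm:
\begin{enumerate}
\item[(a)] $\|\OP(c)\|\le\sup|c|+O(\ml E)$, and $\OP(c)\ge-O(\ml E)$ if $c\ge0$;
\item[(b)] $\OP(\phi\otimes a)=\Op(\phi)\Op(a)_v(t)\Op(\chi)+O(\ml E)$;
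\item[(c)] $\frac i\eta[\Op(\tilde\chi f),\OP(c)]=\OP\big(f^u(\rho)X^u_{\rho'}c\big)+O(\ml E)$;
\item[(d)] $[P_v,\OP(c)]=O(\h\lambda)$.
\end{enumerate}
The same holds for the evolution backward in time, with $f^s,X^s$ in place of $f^u,X^u$.
\end{lemm}

\begin{proof}
The cutoffs are invariant under $G_v^s$. By Lemma~\ref{l:flow}, $\chi\,a\circ G_v^s\in S(\lambda e^{|s|}+\delta^{-1})$ and $c^\sharp\in S(\lambda e^{t/2})$. So~\eqref{e:norm} gives (a). Since $\{p_v,\chi\}=0$, we have $\{p_v,c^\sharp\}\in\lambda S(\lambda e^{t/2})$, and~\eqref{e:gen} gives (d). By~\eqref{e:egorov},
\begin{equation}\label{e:half}
\Op(\chi a)_v(\pm t/2)=\Op(\chi\,a\circ G_v^{\pm t/2})+O(\h\lambda e^{t/2}),
\end{equation}
and likewise with $\tilde\chi$.

The operators $\Op(\chi)$ and $\Op(\tilde\chi)$ commute with $U_v(t)$ up to $O(\h t/\delta)$. Hence the right side of (b) is $\Op(\tilde\chi\phi)\Op(\chi a)_v(t)+O(\ml E)$. Conjugating by $U_v(t/2)$ and using~\eqref{e:half} and~\eqref{e:prod}, we obtain (b).

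For (c), apply~\eqref{e:half} to $\tilde\chi f$ with $\lambda=1$, and then~\eqref{e:prod}. After conjugation by $U_v(t/2)$, the left side is the quantization of $e^{-t}\{f\circ G_v^{-t/2},c^\sharp\}$, up to $O(e^{-t/2}+\lambda^4\eta)$. By Lemma~\ref{l:flow}, the value of this symbol at $G_v^{t/2}\rho$ is
$$e^{-t}\{f,\chi\,c(\cdot,G_v^t\,\cdot)\}(\rho)=\chi f^u(\rho)(X^u_{\rho'}c)(\rho,G_v^t\rho)+O\big(e^{-t}(\delta^{-1}+\lambda t)+\lambda\delta t\big).$$
The remainder is $O(\ml E)$ pointwise. As a function of $G_v^{t/2}\rho$ it lies in $\lambda S(\lambda e^{t/2})$, so~\eqref{e:norm} concludes. The backward case is identical.
\end{proof}

\subsection{Proof of Theorem~\ref{t:A}}
Take $t=\tau_\h$, $v=\eps V$, $\lambda=1$ and $\delta=t^{-2}+\eps\|V\|_{\ml C^2}$. Then $t\to\infty$ and $\ml E\to0$. By~\eqref{e:narrow}, after changing $\psi=\psi_\h$ by $o(1)$, we may assume that it is spectrally supported in $|P_0-1/2|\le R\h$, where $R\le t$ and $R=o(\eps e^t)$. Then $\|(P_0-1/2)U_v(t)\psi\|\to0$, so any accumulation point $\mu$ is a probability measure on $S^*M$.

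Let $F=\Op(\tilde\chi V)$. By~\eqref{e:elliptic}, $\Op(\chi)\psi=\psi+O(\h t^6)$ and $F\psi=V\psi+O(\h t^6)$. Thus
$$(P_v-\eps F-1/2)\psi=o(\eps\eta).$$
For fixed smooth $c$, this gives $\la[P_v-\eps F,\OP(c)]\psi,\psi\ra=o(\eps\eta)$. Since $\h=o(\eps\eta)$, parts (c) and (d) of Lemma~\ref{l:two} imply
$$\la\OP(V^u(\rho)X^u_{\rho'}c)\psi,\psi\ra\to0.$$
Let $0\le\phi\le1$ be smooth and supported in $\{f_V\ne0\}$. Take $c=(\phi/V^u)\otimes b$, with $b$ arbitrary. By~\eqref{e:cobord}, (a) and (b), we find for every smooth $a$ that
$$\la\OP(\phi\otimes a)\psi,\psi\ra\to\mu_0(\phi)L(a).$$
If $a\ge0$, then $1\otimes a\ge\phi\otimes a$, so $\mu(a)\ge\mu_0(\phi)L(a)$. Hence $\mu\ge\mu_0\{f_V\ne0\}\,L$.

It remains to show that $\mu_0(Z_j)=0$, where $Z_j=\{X_0^jf_V=0,\ X_0^{j+1}f_V\ne0\}$, since these sets cover $\{f_V=0\}\setminus\ml C_V$. By~\eqref{e:narrow}, $\limsup_\h\|U_0(s)\psi-e^{-is/(2\h)}\psi\|\to0$ as $s\to0$. By Egorov's theorem and~\eqref{e:norm}, $(G_0^s)_*\mu_0\to\mu_0$ in total variation. Each orbit meets $Z_j$ at countably many times, so $\mu_0(G_0^{-s}Z_j)=0$ for almost every $s$. Letting $s\to0$ finishes the proof.\qed

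\section{Perturbations at small scales}\label{s:tools}

\subsection{Preliminary observations}
From now on $\h^{1-\gamma}\le\eps\le\h^\gamma$, where we may assume $\gamma<1/10$. The parameter $\Lambda$ is either $\lh^3$ or $\exp(\lh^\theta)$. We set
$$\delta=\h^{\gamma/4},\qquad\Pi=\chi_0\big((P_0-1/2)/\delta\big).$$
Thus $0\le\Pi\le1$, and $\Pi$ has rank $O(\h^{-2})$. We use the following terms.
\begin{itemize}
\item A potential $v$ is \emph{small} if $\h^{-\gamma/2}v$ is bounded in $\ml C^\infty$.
\item A function on $M$ or $S^*M$ is \emph{mild} if it belongs to $\Lambda^KS(\Lambda^K)$ for some $K$.
\item $A\approx B$ means that $\|A-B\|=O(\h^c)$ for some $c>0$. Such errors absorb all fixed powers of $\Lambda$.
\item An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\h^N)$ for every $N$.
\end{itemize}
Exponents such as $K$ and $m$ never depend on $\h$, and $\h$ is always small enough. Estimates are uniform in $\eps$, in times within the stated ranges, and on bounded subsets of the symbol classes. Since $|\mathsf g_j|\le j\lh$ for all $j$ w.o.p., the potential $\eps V$ is small w.o.p.

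Let $v$ be small. Fourier inversion and Duhamel's formula give $\Pi\approx\chi_0((P_v-1/2)/\delta)$, and the functional calculus gives $\Pi\approx\Op(\chi)$. Therefore, \emph{up to $\approx$, the operator $\Pi$ commutes with $U_v(s)$ for all real $s$, with mild potentials, and with quantizations of mild symbols}. We use this without further comment. If $\|B\|=O(1)$ and $B\Pi\approx\Pi B$, then for $j=1,2$
\begin{equation}\label{e:power}
\|B\Pi^j\|^2=\|\Pi^jB^*B\Pi^j\|\le C\|B\Pi^{2j}\|+O(\h^c).
\end{equation}

\begin{lemm}
Let $v$ be small, let $a$ be mild, and let $W$ be a mild real potential. For $s=O(\log\Lambda)$,
\begin{align}
\Op(a)_v(s)\Pi&\approx\Op(a\circ G_0^s)\Pi,\label{e:mild}\\
U_{v+\h W}(s)\Pi&\approx U_v(s)\Op\big(e^{-i\int_0^sW\circ G_0^{s'}ds'}\big)\Pi.\label{e:phase}
\end{align}
If $A=\Op(a)$ with $a\in S(1)$, $W\in\lambda S(\lambda)$ with $\lambda=\Lambda^K$, and $0\le s\le\lh-2\log\lambda$, then
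\begin{equation}\label{e:insens}
\|(A_{v+\h W}(s)-A_v(s))\Pi\|\le C\lambda^3\h e^s+O(\h^c).
\end{equation}
\end{lemm}

\begin{proof}
The functions on $S^*M$ appearing in the first two formulas are mild. For mild $b$, we have $\{p_v,b\}-X_0b=O(\delta\Lambda^{O(1)})$ on $\supp\chi$. So~\eqref{e:mild} follows from~\eqref{e:gen} and Duhamel's formula. Next, $W\Pi\approx\Op(W)\Pi$. Multiply the right side of~\eqref{e:phase} on the left by $U_{v+\h W}(-s)$. By~\eqref{e:mild}, the derivative in $s$ of the product is $\approx0$, which proves~\eqref{e:phase}.

Finally, $[W,A_v(s)]\Pi\approx[\Op(\tilde\chi W),\Op(\chi a)_v(s)]$. Conjugate by $U_v(s/2)$ and apply~\eqref{e:egorov} and~\eqref{e:prod} in the class $S(\lambda e^{s/2}+\delta^{-1})$. This bounds the commutator by $C\lambda^3\h e^s+O(\h^c)$. Duhamel's formula then gives~\eqref{e:insens}.
\end{proof}

\subsection{States carried by thin sets}

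\begin{prop}\label{p:thin}
For all $m,K\ge1$ there is $K_0\ge3$ with the following property. Let $K'\ge K_0$ and $t=\lh-K'\log\Lambda$. Let $(\Gamma',\Gamma)$ be a thin pair. Let $\Theta',\Theta$ be mild functions with values in $[0,1]$, supported within $\Lambda^{-2K'}$ of $\Gamma'$ and $\Gamma$ respectively. Then, for small $v$ and $a\in S(\Lambda^K)$,
$$\|\Op(\Theta')\Op(a)_v(\pm t)\Op(\Theta)\Pi\|\le|L(a)|+\Lambda^{-m}.$$
\end{prop}

\begin{proof}
We may assume $L(a)=0$. We treat $+t$; the other case uses the stable horocycle flow. Here $\eta=\Lambda^{-K'}$. Take $f,\phi$ from Lemma~\ref{l:angular}, and let $E,E'$ be the values of $f$ on $\Gamma,\Gamma'$. Put $F=\Op(\tilde\chi f)$, $R=\Op(\Theta)\Pi$ and $R'=\Op(\Theta')\Pi$. By~\eqref{e:norm} and~\eqref{e:prod},
$$(F-E)R=O(\eta^2),\qquad(F-E')R'=O(\eta^2).$$
Let $Y$ be a power of $\Lambda$, chosen below. For $0\le y\le Y$ set
$$c_y(\rho,\rho')=\phi(\rho)\,a\big(H^{yf^u(\rho)}\rho'\big),\qquad\ml M(y)=(R')^*\OP(c_y)R.$$
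In our frame $dH^y$ is a quadratic polynomial in $y$ with constant coefficients. So $c_y\in S(\lambda)$ with $\lambda=Y^2\Lambda^K$, and $\ml E=O(\lambda^4\eta^{1/2})$. Since $\partial_yc_y=f^u(\rho)X^u_{\rho'}c_y$, Lemma~\ref{l:two}(c) gives
$$\ml M'(y)=i\sigma\ml M(y)+O(\lambda^4\eta^{1/2}),\qquad\sigma:=(E'-E)/\eta.$$
Consequently,
$$\ml M(0)=(R')^*\OP\Big(\frac1Y\int_0^Ye^{-i\sigma y}c_y\,dy\Big)R+O(Y\lambda^4\eta^{1/2}).$$
As $|f^u|\ge c$ on $\supp\phi$, Theorem~\ref{t:horo} and Lemma~\ref{l:two}(a) yield
$$\|\ml M(0)\|\le C\Lambda^{k_0K}Y^{-\kappa}+CY\lambda^4\eta^{1/2}.$$
Choose first $Y$, then $K_0$, so that both terms are $O(\Lambda^{-4m-1})$. By Lemma~\ref{l:two}(b), $\ml M(0)=\Op(\Theta')\Op(a)_v(t)\Op(\Theta)\Pi^3+O(\ml E)$. Two applications of~\eqref{e:power} conclude.
\end{proof}

\subsection{An auxiliary noise}\label{ss:noise}
We introduce random bumps which change phases but hardly change trajectories, in the spirit of~\cite{IV,Mo}. Let $\ell$ be a negative power of $\Lambda$. Let $x_1,\dots,x_Q$ be a maximal $\ell$-separated subset of $M$, so that $Q=O(\ell^{-2})$. Choose $q_k\in S(1/\ell)$ on $M$, with values in $[0,1]$, equal to $1$ on $B(x_k,3\ell)$ and supported in $B(x_k,4\ell)$. Then $\sum_kq_k\le C$, and
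\begin{equation}\label{e:visit}
\arc(\rho)\cap\overline B(x_k,2\ell)\ne\emptyset\quad\Longrightarrow\quad\int_0^{r_0}q_k\circ G_0^s(\rho)\,ds\ge\ell.
\end{equation}
Fix an even real function $\vartheta$ supported in $[-1/4,1/4]$, with $\int\hat\vartheta^2=1$ and $|\hat\vartheta(y)|\le Ce^{-|y|^{1/2}}$; a Gevrey bump function will do. Let $\omega_1,\dots,\omega_Q$ be independent of each other and of $V$, with density $\ell\,\hat\vartheta(\ell y)^2$. Put
$$W_\omega=\sum_k\omega_kq_k.$$
We have $\max_k|\omega_k|\le\Lambda/\ell$ w.o.p. On this event $W_\omega$ is mild and $\h W_\omega$ is small. The next lemma allows us to add or remove this noise.

\begin{lemm}\label{l:transfer}
Let $\ml F=\ml F_\h$ satisfy $|\ml F(v)-\ml F(v')|\le\Lambda^2\h^{-1}\|v-v'\|_\infty$, and let $m>0$. Then $\ml F(\eps V)=O(\Lambda^{-m})$ w.o.p.\ if and only if $\ml F(\eps V+\h W_\omega)=O(\Lambda^{-m})$ w.o.p.
\end{lemm}

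\begin{proof}
Fix $\omega$ with $\max|\omega_k|\le\Lambda/\ell$. Let $W'$ be the projection of $W_\omega$ on the span of the $e_j$, $j\le J$. By Sobolev's inequality and Weyl's law,
$$\|W_\omega-W'\|_\infty\le CJ^{-1}\|W_\omega\|_{H^4}\le\Lambda^{-m-2}$$
if $J$ is a large enough power of $\Lambda$. So we may replace $W_\omega$ by $W'$. Adding $w=\h\eps^{-1}W'$ to $V$ translates the sequence $(\mathsf g_j)$ by a vector of Euclidean norm at most $\h^\gamma J^{\log\log J}\|W_\omega\|_{L^2}$. This is at most $1$, because $\log\Lambda\log\log\Lambda=o(\lh)$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
$$\IP(V+w\in\Omega)^2\le e\,\IP(V\in\Omega),\qquad\IP(V\in\Omega)^2\le e\,\IP(V+w\in\Omega)$$
for every Borel set $\Omega$. It remains to integrate in $\omega$.
\end{proof}

Since $\|U_v(T)-U_{v'}(T)\|\le|T|\h^{-1}\|v-v'\|_\infty$, the lemma applies to the quantities considered below, for which $|T|\le\Lambda$. We write $v=\eps V$ and $U_\omega=U_{v+\h W_\omega}$.

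\section{Equidistribution of prescribed data}\label{s:prescribed}

In this section $\Lambda=\exp(\lh^\theta)$. Let $K'$ be the constant $K_0$ of Proposition~\ref{p:thin} for $m=6$ and $K=1$. Put $t=\lh-K'\log\Lambda$.

\subsection{Statement of the main estimate}

\begin{prop}\label{p:prescribed}
Let $a\in\ml C^\infty(S^*M)$. Uniformly in $T\in[t,\Lambda]$ and in deterministic unit vectors $\psi=\Pi\psi$, we have w.o.p.
$$\la\Op(a)_{\eps V}(T)\psi,\psi\ra=L(a)+O(\Lambda^{-1}).$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Changing the data by $o(1)$, we may assume $\psi_\h=\Pi\psi_\h$. By~\eqref{e:gen}, $\tau\mapsto\mu_\h(\tau)(a)$ is uniformly Lipschitz. Apply the proposition on a grid of mesh $1/\Lambda$ in $[t,\Lambda]$, and use the Borel--Cantelli lemma. This gives almost sure convergence, uniformly on $[t,\Lambda]$. By~\eqref{e:norm}, countably many $a$ and $\theta$ suffice.

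Now assume~\eqref{e:narrow}. Any choice of times in $[|\log\eps|+R_\h,t]$ satisfies the hypotheses of Theorem~\ref{t:A}. Since $\ml C_V=\emptyset$ almost surely, the convergence is uniform on this interval too.
\end{proof}

\subsection{Proof of Proposition~\ref{p:prescribed}}
We may assume that $a$ is real and $L(a)=0$. Put $A=\Op(a)$ and $\ell=\Lambda^{-3K'}$. By Lemma~\ref{l:transfer}, it suffices to fix a small $v$ and to show that, w.o.p.\ in $\omega$,
$$\ml X(\omega):=\la AU_\omega(T)\psi,U_\omega(T)\psi\ra=O(\Lambda^{-1}).$$

\subsubsection{Removing the noise from the last part of the evolution}
Set
$$r=4\log(\Lambda/\ell),\qquad n_k=\int_0^rq_k\circ G_0^s\,ds,\qquad w_\omega=U_\omega(T-t)\psi.$$
The functions $n_k$ are mild, and we write $\mathbf n=(n_k)_k$. Suppose that $\max|\omega_k|\le\Lambda/\ell$. Then $\Pi w_\omega\approx w_\omega$. Using~\eqref{e:insens} at time $t-r$ and~\eqref{e:phase} at time $r$, we get
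$$\ml X(\omega)=\big\la A_v(t)\Op(e^{-i\omega\cdot\mathbf n})w_\omega,\Op(e^{-i\omega\cdot\mathbf n})w_\omega\big\ra+O(\Lambda^{-1}).$$
Choose $\Lambda^{O(1)}$ real mild functions $\zeta_b$ with $\sum_b\zeta_b^2=1$ on $S^*M$, and points $\rho_b\in\supp\zeta_b$. We take the supports of diameter at most $\ell$, and so small that $\omega\cdot\mathbf n$ varies by at most $1/\Lambda$ on each of them, for all $\omega$ as above. Define
$$\ml J:L^2(M)\to\bigoplus_bL^2(M),\qquad\ml Jw=(\Op(\zeta_b)w)_b.$$
Then $\|\ml J\|\le2$. For every $\omega\in\IR^Q$, put
$$z_\omega=\big(e^{-i\omega\cdot\mathbf n(\rho_b)}\Op(\zeta_b)w_\omega\big)_b,\qquad\ml A=\ml J\Pi A_v(t)\Pi\ml J^*.$$
By~\eqref{e:norm} and~\eqref{e:prod}, $\ml J^*z_\omega=\Op(e^{-i\omega\cdot\mathbf n})w_\omega+O(\Lambda^{-1})$ w.o.p. Hence, w.o.p.,
\begin{equation}\label{e:model}
\ml X(\omega)=\la\ml Az_\omega,z_\omega\ra+O(\Lambda^{-1}).
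\end{equation}
The self-adjoint operator $\ml A$ does not depend on $\omega$.

\subsubsection{Fourier transform in the noise}
As in von Neumann's model of measurement, the variable dual to $\omega_k$ records the time spent near $x_k$. Let $p$ be the smallest even integer above $\lh$. Put $\Phi(\omega)=\prod_k\ell^{1/2}\hat\vartheta(\ell\omega_k)$ and
$$\mathbf z(N)=(2\pi)^{-Q/2}\int_{\IR^Q}e^{i\omega\cdot N}\Phi(\omega)\,z_\omega^{\otimes p}\,d\omega.$$
Since $\Phi^2$ is the density of $\omega$, Plancherel's formula gives
\begin{equation}\label{e:planch}
\IE\la\ml Az_\omega,z_\omega\ra^p=\int\la\ml A^{\otimes p}\mathbf z(N),\mathbf z(N)\ra\,dN,\qquad\int\|\mathbf z(N)\|^2dN\le4^p.
\end{equation}

The transform of $\Phi$ is supported in $[-\ell/4,\ell/4]^Q$. In each tensor factor, $U_v(s)$ does not act on $N$, while $e^{-isW_\omega(x)}$ translates $N$ by $s(q_k(x))_k$. For $s\ge0$, this vector has nonnegative entries with sum at most $Cs$. By Trotter's formula and dominated convergence, $\Phi w_\omega^{\otimes p}$ is a limit in $L^2(d\omega)$ of products of such operators applied to $\Phi\psi^{\otimes p}$. Finally, $e^{-i\omega\cdot\mathbf n(\rho_b)}$ translates $N$ by $\mathbf n(\rho_b)$. So the component $(b_1,\dots,b_p)$ of $\mathbf z(N)$ vanishes unless there is $N'\in\IR^Q$ with
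$$\max_k|N_k-N_k'|\le\ell/4,\qquad N_k'\ge\sum_{i=1}^pn_k(\rho_{b_i})\ \text{ for all }k,\qquad\sum_kN_k'\le Cp\Lambda.$$

Fix $N$ with $\mathbf z(N)\ne0$. Let $E_N$ be the union of the balls $\overline B(x_k,\ell)$ such that $N_k\ge3\ell/4$. There are at most $2Cp\Lambda/\ell\le\Lambda^2/\ell$ of them. The balls $\overline B(x_k,\ell)$, $1\le k\le Q$, cover $M$. So by~\eqref{e:visit}, every index $b$ occurring in a nonzero component of $\mathbf z(N)$ satisfies $\arc(\rho_b)\subset E_N$. Let $\mathbf 1_N$ be the projection of $\bigoplus_bL^2(M)$ onto the indices with this last property. We have shown that
\begin{equation}\label{e:supp}
\mathbf z(N)=\mathbf 1_N^{\otimes p}\,\mathbf z(N).
\end{equation}

\subsubsection{Conclusion}
Apply Lemma~\ref{l:cover} with $n=\Lambda^2$. It splits these indices into $O(\Lambda^2)$ groups. In each group, the supports of the $\zeta_b$ lie within $C\Lambda^2\ell=o(\Lambda^{-2K'})$ of one segment. For the $j$-th group, let $\mathbf 1^j$ be the corresponding projection. Let $\Theta_j$ be a mild cutoff equal to $1$ on these supports and supported within $\Lambda^{-2K'}$ of the segment. Then $\Pi\ml J^*\mathbf 1^j\approx\Op(\Theta_j)\Pi\ml J^*\mathbf 1^j$. Proposition~\ref{p:thin} gives $\|\mathbf 1^i\ml A\mathbf 1^j\|=O(\Lambda^{-6})$ for all $i,j$. Summing, we obtain $\|\mathbf 1_N\ml A\mathbf 1_N\|\le C\Lambda^{-2}$, uniformly in $N$.

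By~\eqref{e:planch} and~\eqref{e:supp}, $\IE\la\ml Az_\omega,z_\omega\ra^p\le(4C\Lambda^{-2})^p$. Hence
$$\IP\big(|\la\ml Az_\omega,z_\omega\ra|>\Lambda^{-1}\big)\le(4C/\Lambda)^p=O(\h^\infty).$$
Together with~\eqref{e:model}, this proves the proposition.\qed

\section{Absence of revivals}\label{s:revivals}

For quantum cat maps, revivals at logarithmic times produce eigenfunctions which do not equidistribute~\cite{FND}. We now exclude even partial revivals, in operator norm, at suitable multiples of $\lh$. In this section $\Lambda=\lh^3$, and
$$\ml N(b,T,a):=\|\Op(b)U_{\eps V}(T)\Op(a)\Pi\|.$$

\begin{prop}\label{p:revival}
For every integer $n\ge2$ and every $m\ge1$ there is $m^*(n,m)$ with the following property. For every $K\ge1$ and every $K'$ large enough in terms of $n,m,K$, we have w.o.p.
$$\ml N\big(b,\,n\lh-K'\log\Lambda,\,a\big)=O(\Lambda^{-m}),$$
uniformly in deterministic $a,b\in S(\Lambda^K)$ with values in $[0,1]$ and $L(a^2),L(b^2)\le\Lambda^{-m^*(n,m)}$.
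\end{prop}

It will be important that $m^*$ does not depend on $K$.

\subsection{Preliminary lemma}
With the notation of Section~\ref{ss:noise}, let $(\varphi_k)$ be a mild partition of unity on $M$ with $\supp\varphi_k\subset B(x_k,2\ell)$. Put $g_k=r_0^{-1}\int_0^{r_0}\varphi_k\circ G_0^s\,ds$. Then
\begin{equation}\label{e:gk}
\sum_kg_k=1,\qquad0\le g_k\le C\ell,\qquad\sum_kg_k^2\le C\ell.
\end{equation}
Choose $\Theta_k\in S(1/\ell)$ with values in $[0,1]$, equal to $1$ on $\supp g_k$ and supported within $C\ell$ of the bush $\ml B_{x_k}$. Thus $L(\Theta_k^2)=O(\ell)$.

The following lemma lets us cut the evolution at an intermediate time, as if the noise at that time were independent of the rest. This is analogous to one-block decoupling for polynomials~\cite{OZ}.

\begin{lemm}\label{l:split}
Let $a,b$ be mild with values in $[0,1]$, let $t,t'\in[1,\Lambda/2]$, and let $m\ge1$. Suppose that w.o.p.
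$$\max_k\ml N(b,t,\Theta_k)+\max_k\ml N(\Theta_k,t',a)=O(\Lambda^{-4m-4}).$$
Then $\ml N(b,t+t',a)=O(\Lambda^{-m})$ w.o.p.
\end{lemm}

\begin{proof}
Put $\ml L=\Pi\Op(b)U_\omega(t)$, $\ml R=U_\omega(t')\Op(a)\Pi$ and $Z=\ml L\ml R$. By Lemma~\ref{l:transfer}, w.o.p.,
\begin{equation}\label{e:hyp}
\max_k\|\ml L\Op(\Theta_k)\|+\max_k\|\Op(\Theta_k)\ml R\|=O(\Lambda^{-4m-4}).
\end{equation}
By the same lemma and~\eqref{e:power}, it suffices to prove that $\|Z\|=O(\Lambda^{-2m})$ w.o.p. We apply Lemma~\ref{l:matrix} on the range of $\Pi$. As there, a superscript $(k)$ means that $\omega_k$ is replaced by an independent copy $\omega_k'$, and
$$\|(B_k)\|_c=\Big\|\sum_kB_k^*B_k\Big\|^{1/2},\qquad\|(B_k)\|_{rc}=\max\big\{\|(B_k)\|_c,\|(B_k^*)\|_c\big\}.$$
Let $\Omega$ be the event that $v$ is small, that all $|\omega_k|,|\omega_k'|$ are at most $\Lambda/\ell$, and that~\eqref{e:hyp} holds for $\omega$ and for every $\omega^{(k)}$. It has overwhelming probability.

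\emph{Step 1: a decomposition into centred terms.} Let $n_k=\int_0^{r_0}q_k\circ G_0^s\,ds$, $\mathbf n=(n_k)_k$, and
$$Z_k=\Pi\Op(b)U_\omega(t-r_0)U_v(r_0)\Op(g_ke^{-i\omega\cdot\mathbf n})\ml R.$$
On $\Omega$, \eqref{e:phase} gives $Z_k\approx\ml L\Op(g_k)\ml R$, so $\sum_kZ_k\approx Z$.

The matrix $Z_k$ is an entire function of $\omega_k$. Let $\operatorname{Im}\omega_k=-y\le0$. Since $q_k\ge0$, the operator $U_\omega(s)$ is a contraction for $s\ge0$. By~\eqref{e:visit}, $n_k\ge\ell$ on $\supp g_k$. The trivial bound $\|\Op(c)\|\le C\h^{-2}\sup|c|$ therefore gives $\|Z_k\|\le C\h^{-2}e^{-\ell y}$. The density of $\omega_k$ is entire and decays rapidly in horizontal strips. By Plancherel's formula, its $L^1$ norm on the line $\operatorname{Im}\omega_k=-y$ is at most $e^{\ell y/2}$. Shift the contour and let $y\to\infty$. We find that the expectation of $Z_k$ in $\omega_k$ alone is exactly zero, for all values of the other variables.

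\emph{Step 2: resampling the propagator.} We claim that on $\Omega$, for $|s|\le\Lambda$,
\begin{equation}\label{e:square}
\big\|\big((U_\omega^{(k)}(s)-U_\omega(s))\Pi\big)_k\big\|_{rc}\le C\Lambda\ell^{-1/2}.
\end{equation}
For $|s|\le r_0$, \eqref{e:phase} shows that the $k$-th entry is $\approx U_\omega(s)\Op(d_k)\Pi$, where
$$d_k=\exp\Big(-i(\omega_k'-\omega_k)\int_0^sq_k\circ G_0^{s'}ds'\Big)-1.$$
An arc of length $r_0$ meets $O(1/\ell)$ of the supports of the $q_k$. Hence $\sum_k|d_k|^2\le C/\ell$, and the norm $\|\cdot\|_c$ of the family is $O(\ell^{-1/2})$. For general $s$, write $s=Js_0$ with $|s_0|\le r_0$ and $J=O(\Lambda)$, and use
$$U_\omega^{(k)}(s)-U_\omega(s)=\sum_{j=0}^{J-1}U_\omega^{(k)}\big((J-1-j)s_0\big)\big(U_\omega^{(k)}(s_0)-U_\omega(s_0)\big)U_\omega(js_0).$$
The left factors are unitary, and the right factors are unitary and independent of $k$. So neither changes $\|\cdot\|_c$. Taking adjoints amounts to changing $s$ to $-s$, and~\eqref{e:square} follows. In particular, on $\Omega$,
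$$\|(Z-Z^{(k)})\|_{rc}\le\beta_1:=C\Lambda\ell^{-1/2}.$$

\emph{Step 3: resampling the terms $Z_k$.} On $\Omega$ we have $Z_k^{(k)}\approx\ml L^{(k)}\Op(\Theta_k)\Op(g_k)\ml R^{(k)}$. By~\eqref{e:gk} and~\eqref{e:square},
$$\|(\Op(g_k)\ml R^{(k)})\|_c\le\|(\Op(g_k)\ml R)\|_c+C\ell\,\|(\ml R^{(k)}-\ml R)\|_c\le C\Lambda\ell^{1/2}.$$
With~\eqref{e:hyp}, this gives $\|(Z_k^{(k)})\|_c\le C\Lambda^{-4m-3}\ell^{1/2}$. The adjoints are bounded in the same way, with $\Op(\Theta_k)$ placed on the right of $\Op(g_k)$. The same bounds hold for $(Z_k)$. Hence, on $\Omega$,
$$\|(Z_k-Z_k^{(k)})\|_{rc}\le\beta_2:=C\Lambda^{-4m-3}\ell^{1/2}.$$

\emph{Step 4: moments.} The product $\beta_1\beta_2=O(\Lambda^{-4m-2})$ does not involve $\ell$. Fix $N$ and let $p=\lceil N\lh/\log\Lambda\rceil$, so that $2p\beta_1\beta_2\le\Lambda^{-4m-1}$. Lemma~\ref{l:matrix}, applied to $Z/2$ and $Z_k/2$, and Markov's inequality give
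$$\IP(\|Z\|>2\Lambda^{-2m})\le\Lambda^{4mp}\Big(C\h^{-2}\Lambda^{-(4m+1)(p-1)}+O(\h^\infty)\Big)=O(\h^{N-3}).$$
Since $N$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p:revival}}
Let $m'=4m+4$ and suppose that $L(a^2),L(b^2)\le\Lambda^{-2m'}$. For $K_1$ large enough in terms of $m$ and $K$, put $t=\lh-K_1\log\Lambda$ and $\ell=\Lambda^{-3K_1}$. Apply Proposition~\ref{p:thin} with $\Theta=\Theta'=\Theta_k$, to $b^2$ at time $t$ and to $a^2$ at time $-t$. Whenever $\eps V$ is small, we get
\begin{equation}\label{e:base}
\max_k\ml N(b,t,\Theta_k)=O(\Lambda^{-m'}),\qquad\max_k\ml N(\Theta_k,t,a)=O(\Lambda^{-m'}).
\end{equation}
For $n=2$, take $m^*(2,m)=2m'$ and $K_1=K'/2$, and apply Lemma~\ref{l:split} with $t'=t$.

For $n\ge3$ we use induction, with $m^*(n,m)=\max\{2m',m^*(n-1,m')\}$. Fix $K_1$ so large that~\eqref{e:base} holds and $L(\Theta_k^2)\le\Lambda^{-m^*(n-1,m')}$. Put
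$$t'=(n-1)\lh-(K'-K_1)\log\Lambda.$$
If $K'$ is large enough, the induction hypothesis applies to $\Theta_k$ and $a$, with $\max\{K,3K_1\}$ in place of $K$. A union bound gives $\max_k\ml N(\Theta_k,t',a)=O(\Lambda^{-m'})$ w.o.p. Lemma~\ref{l:split} concludes.\qed

\subsection{Proof of Theorem~\ref{t:C}}
We isolate the set of large deviations of the geodesic flow, as in~\cite{AR}, and show that no solution visits it often. Fix a smooth real $a$ with $L(a)=0$ and $|a|\le1$, and fix $0<\alpha<1$. For $\|\psi\|\le1$, put $F_\psi(\tau)=\la\Op(a)_{\eps V}(\tau)\Pi\psi,\Pi\psi\ra$. We first prove that, w.o.p.,
\begin{equation}\label{e:D}
\ml D(\h,\eps):=\sup_{\|\psi\|\le1}\frac1{T_1}\int_0^{T_1}|F_\psi(\tau)|\,d\tau\le C\alpha,\qquad T_1:=\alpha^{-2}\lh,
\end{equation}
where $C$ depends only on $a$.

Let $J=\lceil1/\alpha\rceil$ and $R=K\log\Lambda$. Cut $[0,R]$ into $\lceil R/\alpha\rceil$ equal intervals. Consider the functions $\sigma:[0,R]\to\{\pm1\}$ which are constant on each interval; there are $\Lambda^{O(1)}$ of them. Fix a smooth $\varrho:\IR\to[0,1]$, equal to $0$ on $(-\infty,\alpha]$ and to $1$ on $[2\alpha,\infty)$. Put
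$$a_\sigma=\frac1R\int_0^R\sigma(s)\,a\circ G_0^s\,ds,\qquad b_\sigma=\varrho(a_\sigma).$$
Then $b_\sigma\in S(\Lambda^K)$ and $a_\sigma\le2\alpha+b_\sigma^2$. By Lemma~\ref{l:LD}, $L(b_\sigma^2)\le\Lambda^{-cK}$. Choose $K$ with $cK\ge m^*(n,1)$ for $2\le n\le2J$. Then choose $K'$ large and put $T_0=2\lh-K'\log\Lambda$. By Proposition~\ref{p:revival}, w.o.p., $\eps V$ is small and
\begin{equation}\label{e:orth}
\ml N(b_{\sigma'},jT_0,b_\sigma)=O(\Lambda^{-1})\quad\text{for all }\sigma,\sigma'\text{ and }1\le j\le J.
\end{equation}

We work on this event. The functions $F_\psi$ are uniformly Lipschitz. Given $\psi$, $\tau$ and $1\le j\le J$, we can therefore choose $\sigma_j$ so that
$$|F_\psi(\tau+jT_0+s)|\le\sigma_j(s)F_\psi(\tau+jT_0+s)+C\alpha,\qquad0\le s\le R.$$
Put $B_j=\Op(b_{\sigma_j})U_{\eps V}(\tau+jT_0)\Pi$. By~\eqref{e:mild} and~\eqref{e:norm},
$$\frac1R\int_0^R|F_\psi(\tau+jT_0+s)|\,ds\le C\alpha+\|B_j\psi\|^2.$$
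We have $\|B_j\|\le1+o(1)$, and~\eqref{e:orth} gives $\|B_iB_j^*\|=o(1)$ for $i\ne j$. The operator $\sum_jB_j^*B_j$ has the same norm as the block matrix $(B_iB_j^*)_{i,j}$, and this norm is at most $2$. Hence, for every $\tau$,
$$\frac1{JR}\sum_{j=1}^J\int_0^R|F_\psi(\tau+jT_0+s)|\,ds\le C\alpha+\frac2J.$$
Average over $\tau\in[0,T_1]$. Since $JT_0+R\le C\alpha T_1$, we obtain~\eqref{e:D}.

We now pass to all values of $(\h,\eps)$. For fixed $V$, the function $\ml D$ is locally Lipschitz with constant $O(\h^{-3})$. Indeed, $\partial_\h\Op(a)$ and $\partial_\h\Pi$ are $O(\h^{-2})$. By Duhamel's formula and $\|P_{\eps V}\Pi\|=O(1)$, the derivatives of $U_{\eps V}(\tau)\Pi$ in $\h$ and $\eps$ are $O((1+|\tau|)\h^{-2})$. In each range $2^{-j-1}\le\h\le2^{-j}$, take a $2^{-4j}$-net of the allowed pairs $(\h,\eps)$. By the Borel--Cantelli lemma, almost surely, $\ml D(\h,\eps)\le(C+1)\alpha$ for all small $\h$ and all $\eps\in[\h^{1-\gamma},\h^\gamma]$.

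Finally, let $\psi_\h$ satisfy~\eqref{e:wide}. Then $\Pi U_{\eps V}(\tau)\psi_\h=U_{\eps V}(\tau)\psi_\h+o(1)$, uniformly in $\tau\in\IR$. Cut $I_\h$ into intervals of length $T_1$ and a remainder of length $o(|I_\h|)$. On each interval, apply the bound on $\ml D$ to the state at its left endpoint. The average in Theorem~\ref{t:C} is then at most $(C+1)\alpha+o(1)$. Taking countably many $\alpha$, $\gamma$ and $a$ completes the proof.\qed

\appendix

\section{Semiclassical analysis on manifolds}

We define $\Op$ by patching Weyl quantizations~\cite[Chapter 14]{Zw}. We use volume-preserving charts, so that real symbols give self-adjoint operators. Let $1\le\lambda\le C\h^{-1/2}$, let $a,b\in S(\lambda)$ be supported in a fixed compact subset of $T^*M$, and let $v$ be bounded in $\ml C^\infty$. In operator norm,
\begin{gather}
\|\Op(a)\|\le\sup|a|+O(\h^{1/2}\lambda),\qquad\Op(a)\ge-O(\h^{1/2}\lambda)\ \text{ if }a\ge0,\label{e:norm}\\
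\begin{gathered}\Op(a)\Op(b)=\Op(ab)+O(\h\lambda^2),\\ \tfrac i\h[\Op(a),\Op(b)]=\Op(\{a,b\})+O(\h\lambda^4),\end{gathered}\label{e:prod}\\
\tfrac i\h[P_v,\Op(a)]=\Op(\{p_v,a\})+O(\h\lambda).\label{e:gen}
\end{gather}
In~\eqref{e:prod}, one factor may also be a function on $M$.

These are the rules of the calculus with two parameters~\cite[Section 3]{WZ}. In a chart, dilation by $\lambda$ reduces~\eqref{e:norm} and~\eqref{e:prod} to the usual calculus with parameter $\h\lambda^2$. A change of charts modifies a Weyl symbol by an element of $\h^2\lambda^3S(\lambda)$. Indeed, it moves the midpoint of $x,y$ by $O(|x-y|^2)$, and each factor $x-y$ gains $\h\lambda$ after integration by parts. The commutator expansion for Weyl symbols has no term of second order. So the remainder in~\eqref{e:gen} is $O(\h\lambda+\h^2\lambda^3)=O(\h\lambda)$.

Suppose that $a\circ G_v^s\in S(\lambda(s))$, with $\lambda(s)\le C\h^{-1/2}$, for $s$ between $0$ and $t$. Then~\eqref{e:gen} and Duhamel's formula give Egorov's theorem in the form
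\begin{equation}\label{e:egorov}
\|\Op(a)_v(t)-\Op(a\circ G_v^t)\|\le C\h\Big|\int_0^t\lambda(s)\,ds\Big|.
\end{equation}
If $a$ vanishes where $|p_0-1/2|\le1/\lambda$, then $a/(p_0-1/2)\in\lambda S(\lambda)$, and therefore
\begin{equation}\label{e:elliptic}
\|\Op(a)\psi\|\le C\lambda\|(P_0-1/2)\psi\|+C\h\lambda^3\|\psi\|.
\end{equation}
We also use the functional calculus~\cite{Zw,Ku}: $\zeta(P_0)=\Op(\zeta(p_0))+O(\h)$, and $\Pi=\Op(\chi_0((p_0-1/2)/\delta))+O(\h^c)$ for $\delta=\h^{\gamma/4}$.

\section{A matrix inequality}

The following lemma is a variant of the matrix Efron--Stein inequality of Paulin, Mackey and Tropp~\cite{PMT}. The trace inequality~\eqref{e:trace} and the use of exchangeable pairs are theirs.

\begin{lemm}\label{l:matrix}
Let $Z,Z_1,\dots,Z_Q$ be $d\times d$ matrices depending on independent random variables $V,\omega_1,\dots,\omega_Q$. Assume that $\|Z\|\le1$, that $\|Z_k\|\le B$ with $B\ge1$, and that $Z_k$ has mean zero in $\omega_k$ when the other variables are fixed. Suppose that, outside an event of probability $\varpi$,
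$$\|(Z-Z^{(k)})\|_{rc}\le\beta_1,\qquad\|(Z_k-Z_k^{(k)})\|_{rc}\le\beta_2,\qquad\Big\|Z-\sum_kZ_k\Big\|\le\beta_1\beta_2.$$
Then, for integers $p\ge2$ with $2p\beta_1\beta_2\le1$,
$$\IE\|Z\|^{2p}\le2d\,(2p\beta_1\beta_2)^{p-1}+C\varpi p^2dQB^2\Big(\frac{\beta_1}{\beta_2}+\frac{\beta_2}{\beta_1}\Big).$$
\end{lemm}

\begin{proof}
Replacing each matrix $A$ by $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, we may assume that all matrices are Hermitian, of size $2d$. For Hermitian $A,A',S$, odd $q$ and $s>0$,
\begin{equation}\label{e:trace}
|\tr S(A^q-A'^q)|\le\frac q4\tr\Big[\big(s(A-A')^2+s^{-1}S^2\big)\big(A^{q-1}+A'^{\,q-1}\big)\Big].
\end{equation}
To see this, write matrix entries between an eigenbasis of $A$ and one of $A'$, with eigenvalues $x_i$ and $y_j$. By convexity,
$$|(A^q-A'^q)_{ij}|\le\tfrac q2(x_i^{q-1}+y_j^{q-1})\,|(A-A')_{ij}|.$$
Multiply by $|S_{ij}|$, use $2uw\le su^2+s^{-1}w^2$, and sum over $i,j$.

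Let $2\le j\le p$ and $q=2j-1$. By the mean zero assumption,
$$\IE\tr(Z_kZ^q)=\tfrac12\,\IE\tr\big[(Z_k-Z_k^{(k)})(Z^q-(Z^{(k)})^q)\big].$$
By~\eqref{e:trace} and the symmetry between $\omega_k$ and its copy, this is at most
$$\frac q4\,\IE\tr\Big[\big(s(Z-Z^{(k)})^2+s^{-1}(Z_k-Z_k^{(k)})^2\big)Z^{2j-2}\Big].$$
Take $s=\beta_2/\beta_1$ and sum over $k$. Add the term $\IE\tr[(Z-\sum Z_k)Z^q]$, and use the trivial bounds on the exceptional event. This gives
$$\IE\tr Z^{2j}\le2p\beta_1\beta_2\,\IE\tr Z^{2j-2}+C\varpi pdQB^2(s+s^{-1}).$$
The lemma follows by iteration, starting from $\tr Z^2\le2d$.
\end{proof}

\section{Almost every potential satisfies $\ml C_V=\emptyset$}\label{a:CV}

This property is open and dense~\cite[Appendix C]{Ri}. The almost sure version follows from Bulinskaya's classical argument. In Fermi coordinates $(s,y)$ along the geodesic through $\rho$, we have $X_0^jf_V(\rho)=\pm\partial_s^j\partial_yV(0,0)$. The span of the $e_j$ is dense in $\ml C^\infty(M,\IR)$. Hence the Gaussian vector $\Xi(\rho)=(X_0^jf_V(\rho))_{0\le j\le3}$ is nondegenerate in $\IR^4$. By compactness, its density is bounded uniformly in $\rho$.

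Suppose that $\Xi$ is $N$-Lipschitz and has a zero. Then $|\Xi|\le Nr$ at one of the $O(r^{-3})$ points of a fixed $r$-net of $S^*M$. This event has probability $O(N^4r)$. Let $r\to0$, and then $N\to\infty$.

\end{document}
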